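# The Bethe–Sommerfeld conjecture in negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Bethe–Sommerfeld conjecture of Marcolli and Mathai for the universal cover of every closed negatively curved manifold: the Laplacian plus any smooth periodic potential has only finitely many spectral gaps. At high energy the spectrum is purely absolutely continuous, and the density of states is real analytic and has a complete asymptotic expansion. The high-energy results also hold with a periodic magnetic field of arbitrary flux. The proof uses exponential mixing of the geodesic flow to construct exact plane waves.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$ with negative sectional curvature. Let $X$ be its universal cover and $\Gamma=\pi_1(M)$. Let $V$ be a smooth real function and $B$ a smooth real closed 2-form on $M$. Lift both to $X$, choose a real 1-form $A$ on $X$ with $dA=B$, and put
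$$H=(d+iA)^*(d+iA)+V .$$
This operator is essentially self-adjoint on $C_c^\infty(X)\subset L^2(X)$. Its heat coefficients are denoted by $u_j(x,y)$, with $u_0(x,x)=1$.

**Theorem A.** *There is $z_0>0$ with the following properties.*

1. *The spectrum of $H$ contains $[z_0,\infty)$.*
2. *The spectrum in $(z_0,\infty)$ is purely absolutely continuous. For bounded compactly supported $f$, the $L^2_{\rm loc}$-valued function $(H-z)^{-1}f$ continues holomorphically from $\operatorname{Im}z>0$ across $(z_0,\infty)$.*
3. *The measure $I\mapsto \mathbf 1_I(H)(x,x)$ has a positive real-analytic density $\varrho_x$ on $(z_0,\infty)$. Uniformly in $x$,*
$$\varrho_x(z)\sim\frac{|S^{n-1}|}{2(2\pi)^n}\sum_{j\ge0}u_j(x,x)\,\frac{d^j}{dz^j}z^{n/2-1}\qquad(z\to\infty).$$

**Theorem B.** *If $B=0$, or more generally if $[B]/2\pi\in H^2(M,\mathbb Q)$, then the spectrum of $H$ has only finitely many gaps.*

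There is no pinching, smallness or genericity assumption. By Selberg's lemma, the theorems also cover fields on hyperbolic space that are periodic under a cocompact lattice with torsion.

### Previous results

On $\mathbb R^n$, finiteness of the number of gaps is the classical Bethe–Sommerfeld conjecture. After work in low dimensions, including [DT, Sk], it was proved for smooth potentials in all dimensions $n\ge2$ by Parnovski [Pa], and for periodic magnetic potentials by Parnovski and Sobolev [PSo]. Absolute continuity goes back to Thomas [Th]. Complete expansions of the integrated spectral function are due to Parnovski and Shterenberg [PSh]. These proofs use commutative Fourier analysis.

For nonabelian covers, Sunada [Su] and Brüning–Sunada [BS] showed that a positive Kadison constant gives finitely many gaps in each *bounded* interval. For rational multipliers, positivity was proved for Fuchsian groups in [CHMM, MM]. Mathai [Ma] proved it for a large class of groups satisfying the twisted Baum–Connes conjecture. These results allow $O(z^{n/2})$ gaps below $z$. They were offered in [MM, Ma] as evidence for the *generalized Bethe–Sommerfeld conjecture*, which says that the total number of gaps is finite when $B=0$. Schoen and Tran [ST] also ask for a Riemannian analogue of Parnovski's theorem.

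On hyperbolic space, Karp and Peyerimhoff [KP] estimated the lengths of gaps. Results on continuous and absolutely continuous spectrum have been obtained under convexity or asymptotic curvature conditions [X, DG], and for special classes of Hadamard manifolds, such as homogeneous ones [BMP]. To my knowledge, Theorems A and B are new both for $-\Delta+V$ on the hyperbolic plane and for the Laplacian of a general negatively curved metric.

Some restrictions are necessary. The conjecture needs a geometric hypothesis, since it fails for Mathieu's operator on $\mathbb R$. Below $z_0$ there can be arbitrarily many gaps [MS], and also eigenvalues, such as hyperbolic Landau levels. We make no claim about the spectral type below $z_0$, or about the number of gaps there for irrational flux.

### Method

For each $\xi\in\partial X$ we look for a nowhere vanishing solution of $Hu=\lambda^2u$ that comes in from $\xi$. Its logarithmic derivative solves a Riccati equation on the *compact* space $\Gamma\backslash(X\times\partial X)=SM$. The WKB method gives an approximate solution. The obstacle to correcting it is backscattering from far away, and we show that mixing makes these contributions cancel (§§3–4). The exact plane waves then correct the Hadamard parametrix so that its error is of short range (§5).

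The Riccati equation is modelled on the Green function recursion on trees, as in [KLW], and on the use of leafwise closed forms for positive solutions, as in [Ha]. The use of the Hadamard parametrix on $X$ goes back to Bérard [Bé]. The phase correction in §5 follows the idea of modifiers in long-range scattering. Apart from standard comparison geometry and analysis, the only external input to Theorem A is the following.

**Mixing theorem** (Liverani [Li, Corollary 2.5]). *Let $\varphi_t$ be the geodesic flow, and let $\langle\cdot\rangle$ denote the Liouville average on $SM$. For $0<\vartheta<1$ there are $C,c>0$ such that*
$$|\langle f\cdot g\circ\varphi_t\rangle-\langle f\rangle\langle g\rangle|\le Ce^{-ct}\|f\|_{C^\vartheta}\|g\|_{C^\vartheta}\qquad(t\ge0).$$

### Conventions

Rescale so that the curvature lies in $[-\kappa^2,-1]$. Fix an integer $N\ge3n+6$. Throughout, $\Lambda$ is large and
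$$\lambda\in\mathbb D=\{\lambda\in\mathbb C:|\lambda-\Lambda|<1/\Lambda\}.$$
Constants, and the lower bound on $\Lambda$, may depend on $M,B,V,N$. Constants may also depend on orders of differentiation. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

We write $\Delta=\operatorname{div}\operatorname{grad}$, identify vectors with covectors, and extend the dot product bilinearly. Line integrals $\int_x^y$ are taken along geodesics, and $\gamma_v$ is the geodesic with initial vector $v$. For a complex 1-form $a$ put
$$q(a)=V-\lambda^2-\operatorname{div}a-a\cdot a .$$
If $(d+iA)u=au$, then $(H-\lambda^2)u=q(a)u$.

## 2. The parametrix

### 2.1. Comparison geometry

For $p\in X$ let $r_p=d(p,\cdot)$. For $\xi\in\partial X$ let $r_\xi$ be a Busemann function, with $dr_\xi=\lim_{p\to\xi}dr_p$. Put $\nu_p=\nabla r_p$. We identify $X\times\partial X$ with $SX$ by $(x,\xi)\mapsto\nu_\xi(x)$.

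The Gromov product $(p|p')_x=\frac12(d(x,p)+d(x,p')-d(p,p'))$ extends continuously to $p,p'\in\overline X$. It is 1-Lipschitz in $x$ and is at most $d(x,p)$. Standard comparison gives
$$(p|p')_x\ge\min\{(p|w)_x,(w|p')_x\}-C,\tag{1}$$
$$|\nu_p(x)-\nu_{p'}(x)|\le Ce^{-(p|p')_x},\qquad e^{-\kappa(\xi|\eta)_x}\le|\nu_\xi(x)-\nu_\eta(x)|\quad(\xi,\eta\in\partial X).\tag{2}$$
Directly from the definition,
$$(y|p)_x+(x|p)_y=d(x,y),\qquad (p|p')_y=(p|p')_x+d(x,y)-(y|p)_x-(y|p')_x.\tag{3}$$
If $y$ moves with unit speed along a ray from $x$, then
$$\tfrac{d}{dr}(y|\xi)_x=\tfrac14|\nu_x(y)-\nu_\xi(y)|^2\in[0,1].\tag{4}$$
In particular, both $(y|\xi)_x$ and $(x|\xi)_y$ are nondecreasing along the ray.

### 2.2. Hadamard's construction

We recall the classical construction; see [Hö, §17.4]. Write $r=d(x,y)$. Let $J(x,y)$ be the polar volume density, so that $dy=J\,dr\,dv$. It is symmetric in $x$ and $y$. Put
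$$\Pi(x,y)=\exp\Big(i\int_x^yA\Big),\qquad u_0=\Pi\,(r^{n-1}/J)^{1/2},\qquad \mathcal T_xw=u_0\,r\partial_r(w/u_0),$$
where $\partial_r$ acts on $x$. For $j\ge1$, $u_j$ is the unique smooth solution on $X\times X$ of
$$(j+\mathcal T_x)u_j=-H_xu_{j-1}.$$
With $k_t=(4\pi t)^{-n/2}e^{-r^2/4t}$, these equations say that $\partial_t+H_x$ annihilates the formal series $k_t\sum t^ju_j$.

A superscript $-$ denotes the corresponding object for $(-A,V)$. We need the following known symmetry (compare [Mo]), and include a proof.

**Lemma 1.** $u_j(x,y)=u_j^-(y,x)$.

*Proof.* This is clear for $j=0$. Hence $(\partial_t+H_y^-)(k_t\sum t^ju_j)$ has no $t^{-1}$ term, and has the form $k_t\sum_{j\ge0}t^jv_j$. This series is annihilated by $\partial_t+H_x$, so the $v_j$ satisfy the transport equations in $x$.

On the diagonal, $v_0=-H_xu_0+H_y^-u_0$, and $H^-_yu_0$ is the complex conjugate of $H_xu_0$. In the radial gauge about $y$, both $A$ and $\operatorname{div}A$ vanish at $y$, so $H_xu_0$ is real on the diagonal. Thus $v_0$ vanishes there, and the transport equations force all $v_j=0$. So the $u_j$ also satisfy the transport equations for $H^-$ in $y$. ∎

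For imaginary $\lambda$ set $\Phi_j=\int_0^\infty t^jk_te^{t\lambda^2}dt$, and continue analytically from the upper half-plane. In terms of the modified Bessel function,
$$\Phi_j=2(4\pi)^{-n/2}\Big(\frac{r}{-2i\lambda}\Big)^{j+1-n/2}K_{j+1-n/2}(-i\lambda r).$$
Then $E^0=\sum_{j\le N}u_j\Phi_j$ satisfies $(H_x-\lambda^2)E^0=\delta_y+(H_xu_N)\Phi_N$.

For $r>0$, $\Phi_j$ has a differentiable asymptotic expansion beginning with a multiple of $\lambda^{(n-3)/2-j}e^{i\lambda r}$. Inserting these expansions in $\sum_{j\ge0}u_j\Phi_j$ gives a formal solution off the diagonal,
$$c_n\lambda^{(n-3)/2}e^{i\lambda r}\,\Pi J^{-1/2}\exp\sum_{j\ge1}\lambda^{-j}U_j,\qquad c_n\ne0.$$
Each $U_j$ is a universal polynomial in $r^{\pm1}$ and the quotients $u_i/u_0$. So it is $\Gamma$-invariant, and $U_j(x,y)=U_j^-(y,x)$. Let $E^1$ be this expression with the sum stopped at $j=N$. For $1\le r\le3$ we have $E^0/E^1=1+O(\Lambda^{-N-1})$, with all derivatives.

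Define $\Gamma$-equivariant 1-forms in $x$ by
$$\alpha_{y,0}=\Pi^{-1}(d_x+iA)\Pi-\tfrac12d_x\log J,\qquad \alpha_{y,j}=d_xU_j\quad(j\ge1),$$
and put
$$a_y=i\lambda\,dr_y+\sum_{j=0}^N\lambda^{-j}\alpha_{y,j},\qquad q_y=q(a_y).$$
We have $\operatorname{Re}\alpha_{y,0}=-\frac12d_x\log J$, $d\alpha_{y,0}=iB$, and $d\alpha_{y,j}=0$ for $j\ge1$. Dropping the subscript $y$, the formal equation reads
$$\alpha_0(\nu)=-\tfrac12\Delta r,\qquad 2i\alpha_{j+1}(\nu)=\delta_{j0}V-\operatorname{div}\alpha_j-\sum_{k+l=j}\alpha_k\cdot\alpha_l.\tag{5}$$
Consequently
$$q_y=-\lambda^{-N}\operatorname{div}\alpha_N-\sum_{k,l\le N,\ k+l\ge N}\lambda^{-k-l}\alpha_k\cdot\alpha_l.\tag{6}$$

Our parametrix is $E=\chi(r-1)E^0+(1-\chi(r-1))E^1$. Write $(H_x-\lambda^2)E=\delta_y+Z$. For $r\ge2$,
$$(d_x+iA)E=a_y(x)E,\qquad(d_y-iA)E=a_x^-(y)E,\qquad Z=q_y(x)E.\tag{7}$$
For $r\le3$, the usual Bessel estimates and (6) give the crude bounds
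$$|E|+|\nabla E|\le C\Lambda^nr^{1-n},\qquad|\nabla^2E|\le C\Lambda^nr^{-n},\qquad|Z|+|\nabla Z|\le C\Lambda^{n-N},\tag{8}$$
where the derivatives are gauge-covariant derivatives in $x$.

### 2.3. Estimates at all distances

**Lemma 2.** *Let $\omega_p$ be one of $dr_p$, $\alpha_{p,j}$, $\alpha^-_{p,j}$, with $j\le N$. There is $c\in(0,1]$ such that, for all $k$ and all $x$ at distance at least $1$ from $p$ and $p'$,*
$$|\nabla^k\omega_p(x)|\le C_k,\qquad|\nabla^k(\omega_p-\omega_{p'})(x)|\le C_ke^{-c(p|p')_x}.$$

*Proof.* Write $r=r_p$ and $\nu=\nu_p$. For $r\ge1$ the symmetric endomorphism $\nabla\nu$ is bounded, kills $\nu$, and is at least $1$ on $\nu^\perp$. On covariant tensors the Lie derivative is $\mathcal L_\nu=\nabla_\nu+\mathcal U$, where $\mathcal U$ is the sum of the actions of $\nabla\nu$ on the slots. The operator $\mathcal U$ kills $dr\otimes\dots\otimes dr$, which is parallel along rays, and is at least $1$ on its orthogonal complement. So along a ray, for $r\ge r_1\ge1$, every covariant tensor $\mathsf T$ satisfies
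$$|\mathsf T(r)|\le|\mathsf T(r)(\nu,\dots,\nu)|+e^{-(r-r_1)}|\mathsf T(r_1)|+\sup_{[r_1,r]}|\mathcal L_\nu\mathsf T|.\tag{9}$$
By cocompactness, all our tensors are uniformly bounded at $r=1$, and all derivatives of the curvature, $B$ and $V$ are bounded.

Differentiate $|dr|^2=1$ a total of $k\ge3$ times and commute derivatives. This expresses $\mathcal L_\nu\nabla^kr$ as a polynomial in the tensors $\nabla^lr$ with $1\le l<k$ and in derivatives of the curvature. Also $\nabla^kr(\nu,\dots,\nu)=0$. Induction and (9) bound every $\nabla^kr$, $k\ge 1$.

Next induct on $j$. By (5), $\alpha_j(\nu)$ is bounded with all derivatives. Hence so is $\mathcal L_\nu\alpha_j=d(\alpha_j(\nu))+\iota_\nu d\alpha_j$. The commutator $[\mathcal L_\nu,\nabla]$ has order zero, and its coefficients are bounded with all derivatives. Moreover $\nabla^k\alpha_j(\nu,\dots,\nu)=\nu^k(\alpha_j(\nu))$. Induction on $k$ and (9) prove the first estimate.

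For the second estimate we may assume $m=(p|p')_x\ge10$. It suffices to treat $k=0$. Indeed, the inequality $\|f\|_{C^k}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}$ on unit balls then gives all $k$, with half the exponent.

For $dr_p$ use (2). Now induct on $j$, and put $\delta=\alpha_{p,j}-\alpha_{p',j}$. This form is closed, and
$$\delta(\nu_p)=\alpha_{p,j}(\nu_p)-\alpha_{p',j}(\nu_{p'})+\alpha_{p',j}(\nu_{p'}-\nu_p).$$
On $B(x,m/2)$ the Gromov product of $p,p'$ is at least $m/2$. By (5) and the inductive hypothesis, both $\delta(\nu_p)$ and $\mathcal L_{\nu_p}\delta=d(\delta(\nu_p))$ are $O(e^{-cm/2})$ there. Apply (9) on the last segment of length $m/2$ of $[p,x]$. This proves the claim with a smaller $c$. There are only finitely many steps, and the same argument applies to $\alpha^-$. ∎

From now on $c$ is this constant, and $\theta=c/10$. By the lemma, our forms converge in $C^\infty_{\rm loc}$ as $p\to\xi\in\partial X$. Thus (5), (6) and the lemma hold for sources in $\overline X$. In particular, with all derivatives in $x$,
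$$a_p-a_{p'}=O(\Lambda e^{-c(p|p')_x}),\qquad q_p=O(\Lambda^{-N}),\qquad q_p-q_{p'}=O(\Lambda^{-N}e^{-c(p|p')_x}).\tag{10}$$
For $\operatorname{Re}(a_p-a_{p'})$ the factor $\Lambda$ can be omitted.

Put $\hat J=\max(J,1)$. By Lemma 2, $\log\hat J$ is uniformly Lipschitz in each variable, and
$$|E(x,y)|\le C\Lambda^{(n-3)/2}\hat J(x,y)^{-1/2}e^{Cr/\Lambda}\qquad(r\ge2).\tag{11}$$
If $w$ is within bounded distance of $[x,y]$, then
$$\hat J(x,y)\asymp\hat J(x,w)\hat J(w,y).\tag{12}$$
To see this, move $w$ onto the segment and integrate $\Delta r_x-\Delta r_w=O(e^{-cr_w})$ along the part of $[w,y]$ where $r_w\ge1$.

For $p\in\overline X$ define
$$m_p(x,y)=\hat J(x,y)^{-1/2}\big(\hat J(p,x)/\hat J(p,y)\big)^{1/2},$$
taking a limit if $p\in\partial X$.

**Lemma 3.** *For integers $i,j\ge0$, the integral of $m_p(x,\cdot)$ over*
$$\{y:\ i\le(y|p)_x<i+1,\ \ j\le(x|p)_y<j+1\}$$
*is bounded independently of $i,j,p,x$.*

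*Proof.* Assume that the set is nonempty, and let $w\in[x,p]$ be at distance $i$ from $x$. For $y$ in the set, thinness of triangles shows that $w$ is within bounded distance of all three sides of the triangle $xyp$, and that $d(w,y)=j+O(1)$. By (12), $m_p(x,y)\asymp\hat J(w,y)^{-1}$. Integrate in polar coordinates about $w$. ∎

## 3. Cancellation from mixing

We shall use the following consequence of (2) and the bound on $\nabla\nu_\xi$.

**(H)** A function of $(x,\xi)$ that is $b$-Hölder in $x$, and whose increments in $\xi$ are $O(e^{-b(\xi|\eta)_x})$, is locally $(b/\kappa)$-Hölder as a function of $\pm\nu_\xi(x)\in SX$. The local Hölder norm is controlled by these bounds.

Fix $0<\vartheta<1$. For $\rho\ge1$, give $S_xX$ the metric $d_\rho(v,v')=d(\gamma_v(\rho),\gamma_{v'}(\rho))$. It satisfies $d_\rho(v,v')\ge|v-v'|$. Let $\|\cdot\|_\rho$ be the $\vartheta$-Hölder norm for this metric.

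**Lemma 4.** *There is $c_1>0$ such that, uniformly in $x$, $\rho\ge1$ and $L\ge0$,*
$$\Big|\int_{S_xX}\Psi(v)g(\varphi_{\rho+L}v)\,dv-\langle g\rangle\int_{S_xX}\Psi\,dv\Big|\le Ce^{-c_1L}\|\Psi\|_\rho\|g\|_{C^\vartheta(SM)}.$$

*Proof.* We use Margulis's thickening argument. Normalize both norms to be $1$. In this proof only, $(y,\eta)$ denotes the unit vector at $y$ pointing *towards* $\eta$. Liouville measure is $dy\,d\mu_y(\eta)$, where $\mu_y$ is the visual measure.

The measure $\mu_y$ is the weak limit on $\overline X$ of $R^{-1}\mathbf 1_{B(o,R)}\hat J(y,p)^{-1}dp$ as $R\to\infty$, for any centre $o$. Therefore
$$\frac{d\mu_x}{d\mu_y}(\eta)=\lim_{p\to\eta}\frac{J(y,p)}{J(x,p)}=\exp\Big(-2\operatorname{Re}\int_x^y\alpha_{\eta,0}\Big).\tag{13}$$

Let $v_\eta\in S_xX$ point towards $\eta$, and put $y_\eta=\gamma_{v_\eta}(\rho)$. For $0<\epsilon\le1$, let $\psi_\epsilon(y',\cdot)$ be the probability density proportional to $(\epsilon-d(y',\cdot))_+$. Define
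$$\Xi(y,\eta)=\Psi(v_\eta)\,\psi_\epsilon(y_\eta,y)\,\frac{d\mu_x}{d\mu_y}(\eta).$$
Asymptotic geodesics that start $\epsilon$-close remain $C\epsilon$-close in $SX$. Hence
$$\int_{SX}\Xi=\int\Psi\,dv,\qquad\int_{SX}\Xi\cdot g\circ\varphi_L=\int\Psi(v)g(\varphi_{\rho+L}v)\,dv+O(\epsilon^\vartheta).$$

We now bound the Hölder norm of $\Xi$. On its support, (13) is comparable to $\hat J(x,y)^{-1}$ by (12). Its logarithm is Lipschitz in $y$. Suppose that $(y,\eta)$ is in the support and that $m=(\eta|\eta')_y$ is large. For $w\in[x,y]$ the product $(w|\eta)_y$ is bounded, and by (1) so is $(w|\eta')_y$. Thus (3) gives
$$(\eta|\eta')_w\ge m+d(w,y)-C.$$
By Lemma 2, the logarithm of (13) changes by $O(e^{-cm})$ when $\eta$ is replaced by $\eta'$. Taking $w=x$ and comparing with the hyperbolic plane also gives $d(y_\eta,y_{\eta'})\le Ce^{-m}$.

By (H), for some fixed exponent the Hölder norm of $\Xi$ over $B(y,1)$ is at most $C\epsilon^{-n-1}\hat J(x,y)^{-1}$. It vanishes unless $|d(x,y)-\rho|\le2$. The integral of $\hat J(x,\cdot)^{-1}$ over a shell of bounded width is bounded. So the sum of the $\Gamma$-translates of $\Xi$ has Hölder norm $O(\epsilon^{-n-1})$ on $SM$. Apply the mixing theorem to this sum and $g$, and take $\epsilon=e^{-c'L}$ with $c'>0$ small. ∎

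**Lemma 5.** *Fix $k_1,k_2>0$, and let $T=C_T\log\Lambda$, where $C_T$ is any sufficiently large constant, depending on $k_1,k_2,\vartheta$. Assume the following.*

- *$F$ is a function on $SM$ whose $C^\vartheta$ norm, and each of whose derivatives along the flow, is $O(\Lambda^{-1})$.*
- *$\Psi(v,r)$ is supported in $S_xX\times[T,2T]$. Its $C^\vartheta$ norm in $v$, and each of its $r$-derivatives, is $O(\Lambda^{k_1})$.*

*Then*
$$\iint\Psi(v,r)\,e^{2i\lambda r}\exp\Big(\int_0^rF(\varphi_\tau v)\,d\tau\Big)g(\varphi_rv)\,dv\,dr=O(\Lambda^{-k_2}\|g\|_{C^\vartheta}).$$

*Proof.* Let $\|g\|_{C^\vartheta}=1$. We expand the weight so that each term has a long time gap in which mixing can act. Fix an integer $\ell>k_1+k_2+1$. Let $0=L_0<L_1<\dots<L_\ell$ be constant multiples of $\log\Lambda$, to be chosen below, and require $T\ge L_\ell+1$. Put
$$P_j(v,r)=\exp\int_0^{r-L_j}F(\varphi_\tau v)\,d\tau,$$
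$$\epsilon_j=\exp\Big(\int_{L_{j-1}}^{L_j}F\circ\varphi_{-\tau}\,d\tau\Big)-1,\qquad g_j=g\,\epsilon_1\cdots\epsilon_{j-1}.$$
Since $P_{j-1}=P_j(1+\epsilon_j\circ\varphi_r)$,
$$P_0\cdot g\circ\varphi_r=\sum_{j=1}^\ell P_j\cdot g_j\circ\varphi_r+P_\ell\cdot g_{\ell+1}\circ\varphi_r.$$
The $P_j$ are bounded and $\epsilon_j=O(\Lambda^{-1}\log\Lambda)$. So the last term contributes $O(\Lambda^{-k_2})$.

For the $j$th term put $\rho=r-L_j$. By convexity, $\varphi_\tau v$ and $\varphi_\tau v'$ are within $Cd_\rho(v,v')$ for $0\le\tau\le\rho$. Hence $\|\Psi P_j\|_\rho=O(\Lambda^{k_1})$. Also $\|g_j\|_{C^\vartheta}\le Ce^{C_0L_{j-1}}$, where $C_0$ depends only on the flow. Lemma 4 gives
$$\int\Psi P_j\cdot g_j\circ\varphi_r\,dv=\langle g_j\rangle\int\Psi P_j\,dv+O(\Lambda^{k_1}e^{C_0L_{j-1}-c_1L_j}).$$
Choose the $L_j$ successively so that this error is $O(\Lambda^{-k_2-1})$. Its integral over $r$ is then $O(\Lambda^{-k_2})$.

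The main term is a smooth function of $r$, supported in $[T,2T]$, with every derivative $O(\Lambda^{k_1})$. The factor $e^{2i\lambda r}$ is bounded there. Repeated integration by parts in $r$ finishes the proof. ∎

## 4. Exact plane waves

Let $\mathcal B$ be the Banach space of $\Gamma$-invariant functions on $X\times\partial X$ with finite norm
$$\|g\|=\sup|g|+\sup_{0<d(x,x')\le1}\frac{|g(x,\xi)-g(x',\xi)|}{d(x,x')^\theta}+\sup_{\xi\ne\eta}e^{\theta(\xi|\eta)_x}|g(x,\xi)-g(x,\eta)|.$$
By (H), $\mathcal B$ embeds continuously in $C^\vartheta(SM)$, where from now on $\vartheta=\theta/\kappa$.

Let $\mathcal B^1$ be the analogous space of equivariant families $\beta=(\beta_\xi)$ of **closed** 1-forms on $X$. Values at different points are compared by parallel transport, and differential equations are understood distributionally. The dot product $\mathcal B^1\times\mathcal B^1\to\mathcal B$ is bounded. Define
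$$(\mathcal D\beta)_\xi=-\operatorname{div}\beta_\xi-2a_\xi\cdot\beta_\xi,$$
so that
$$q(a_\xi+\beta_\xi)=q_\xi+(\mathcal D\beta)_\xi-\beta_\xi\cdot\beta_\xi.\tag{14}$$

**Proposition 6.** *For large $\Lambda$, the operator $\mathcal D$ has a right inverse $\mathcal S:\mathcal B\to\mathcal B^1$ of norm $O(\Lambda^{n+2})$.*

*Proof.* **Step 1: an approximate inverse.** Since $da_\xi=iB$, there is a nowhere vanishing function $e_\xi$ with $(d+iA)e_\xi=a_\xi e_\xi$. Put
$$K_\xi(x,y)=E(x,y)\frac{e_\xi(y)}{e_\xi(x)}=\frac{E(x,y)}{\Pi(x,y)}\exp\int_x^ya_\xi.$$
This kernel is $\Gamma$-invariant. The identity $(H-\lambda^2)(e_\xi w)=e_\xi(q_\xi w+\mathcal D\,dw)$ gives
$$\mathcal D\,d_xK_\xi=\delta_y+Y_\xi,\qquad Y_\xi=Z\,\frac{e_\xi(y)}{e_\xi(x)}-q_\xi(x)K_\xi.$$
For $d(x,y)\ge2$, (7) gives
$$d_xK_\xi=(a_y-a_\xi)(x)K_\xi,\qquad Y_\xi=(q_y-q_\xi)(x)K_\xi.\tag{15}$$

Write $s=s_\xi=(y|\xi)_x$ and $t=t_\xi=(x|\xi)_y$. Then $s+t=d(x,y)$ and $d_xt=\frac12(dr_y-dr_\xi)$. Let $T=C_T\log\Lambda$, with $C_T$ to be fixed in Steps 3 and 4. Define operators $S,R_1,R_2$ by integrating $g(y,\xi)\,dy$ against the respective kernels
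$$d_x\big(\chi(t-T)K_\xi\big),\qquad\chi(t-T)Y_\xi,\qquad-K_\xi\,(\Delta_x+2a_y\cdot d_x)\chi(t-T).$$
Step 2 shows that these integrals converge absolutely and locally uniformly. Restricting $y$ to large balls and passing to the limit then shows that $Sg$ is closed and that
$$\mathcal DS=1+R_1+R_2.\tag{16}$$

**Step 2: bounds without cancellation.** Split each kernel into a near and a far part, using the cutoff $\chi(d(x,y)-2)$. Put $m=(\xi|\eta)_x$. By (8) and (10), each near part $k$ satisfies, with $r=d(x,y)$,
$$|k_\xi|\le br^{1-n},\qquad|\nabla_xk_\xi|\le br^{-n},\qquad|k_\xi-k_\eta|\le br^{1-n}e^{-cm}.$$
Here $b=C\Lambda^{n+2}$ for $S$, and $b=C\Lambda^{n+2-N}$ for $R_1$. The near part of $R_2$ is zero. Splitting the integral at $r=2d(x,x')$ shows that such a kernel maps bounded functions to functions that are log-Lipschitz in $x$. So its operator norm on $\mathcal B$ is $O(b)$.

For the far parts, (11) and the formula for $\operatorname{Re}\alpha_{\xi,0}$ give
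$$|K_\xi|\le C\Lambda^{(n-3)/2}m_\xi(x,y)\,e^{C(s+t)/\Lambda}.$$
Thus, by Lemma 3, for $j\le2T$ we have
$$\int_{i\le s<i+1,\ j\le t<j+1,\ r\ge2}|K_\xi|\,dy\le C\Lambda^{(n-3)/2}e^{Ci/\Lambda}.\tag{17}$$

To compare $\xi$ and $\eta$, let $\Omega=\{y:s_\xi\le m/4,\ s_\eta\le m/4\}$. Outside $\Omega$, both $s_\xi$ and $s_\eta$ are at least $m/4-C$, by (1). For $y\in\Omega$ and $w\in[x,y]$, (3) and (4) give $(\xi|\eta)_w\ge m/2+d(x,w)$. Integrating (2) and (10) along $[x,y]$, we find that on $\Omega$
$$|s_\xi-s_\eta|=|t_\xi-t_\eta|\le Ce^{-m/2},\qquad|K_\xi-K_\eta|\le C\Lambda e^{-cm/2}|K_\xi|.$$
The second estimate uses the boundedness of $\operatorname{Re}\int_x^y(a_\xi-a_\eta)$. By (3) we also have, on $\Omega$,
$$|g(y,\xi)-g(y,\eta)|\le C\|g\|e^{-\theta(m+t-s)}.\tag{18}$$

By (10), (15) and Lemma 2, each far part has the form $k_\xi=h_\xi K_\xi$. Here $h_\xi$ is supported in $t_0\le t\le T+1$, and
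$$|h_\xi|+|\nabla_xh_\xi|\le be^{-cs},\qquad|h_\xi-h_\eta|\le be^{-cm/2}\ \text{ on }\Omega.$$
The parameters $(b,t_0)$ are $(C\Lambda,0)$ for $S$, $(C\Lambda^{-N},0)$ for $R_1$, and $(C\Lambda,T)$ for $R_2$. Sum (17) over $i$ and $j$, using $T\le\Lambda^{1/2}$. This yields
$$|kg|+|\nabla_x(kg)|\le Cb\Lambda^{n/2}\|g\|,\tag{19}$$
$$|kg(x,\xi)-kg(x,\eta)|\le Cb\Lambda^{n/2}\big(e^{-2\theta m}+e^{-\theta(m+t_0)}\big)\|g\|.\tag{20}$$
In (20), the first term accounts for the complement of $\Omega$ and for the change of kernel on $\Omega$; recall that $2\theta=c/5<c/4$. The second term comes from (18). In particular,
$$\|S\|\le C\Lambda^{n+2},\qquad\|R_1\|\le C\Lambda^{n+2-N}.$$

**Step 3: cancellation in $R_2$.** We show that, if $C_T$ is large enough,
$$\sup|R_2g|\le C\Lambda^{-n-2}\|g\|.\tag{21}$$
Fix $x,\xi$ and let $\|g\|=1$. Use polar coordinates $y=\gamma_v(r)$ about $x$, and put $W(v,r)=J(x,y)K_\xi(x,y)$. Then $-R_2g(x,\xi)$ is the sum over $l=1,2$ of
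$$\iint\chi^{(l)}(t-T)\,h_l(y)\,W(v,r)\,g(y,\xi)\,dv\,dr,\tag{22}$$
where $h_1=\Delta_xt+2a_y\cdot d_xt$ and $h_2=|d_xt|^2$. By Lemma 2, these functions of $y$ extend to $\partial X$. Outside $B(x,1)$ they satisfy
$$|h_l(y)|\le C\Lambda e^{-cs},\qquad|h_l(y)-h_l(y')|\le C\Lambda e^{-c(y|y')_x}.\tag{23}$$

Set $s_0=(2n+3)\theta^{-1}\log\Lambda$ and $r_0=2s_0$, and require $T\ge r_0$. Let $\sigma(v)$ be the value of $s$ at $\gamma_v(r_0)$. Insert the factor $\chi(\sigma(v)-s_0)$ in (22). By (4), this changes the integrand only where $s\ge s_0$. By (17) and (23), the resulting error is $O(\Lambda^{-n-2})$.

Now let $\sigma(v)\le s_0+1$ and $r\ge r_0$. At $r_0$ we have $t\ge s_0-1$. By (2) and (4), $ds/dr\le Ce^{-2t}$, and so $dt/dr\ge\frac12$. Integrating gives
$$s=\sigma(v)+O(e^{-s_0}),\qquad t=r-\sigma(v)+O(e^{-s_0})\ge r-s_0-2.\tag{24}$$
Let $v_+$ and $v_-$ be the forward and backward endpoints of $\gamma_v$. Then $(y|v_+)_x=(x|v_-)_y=r$, and $(\xi|v_-)_y\ge t-C$ by (1). The pair $(y,v_-)$ corresponds to the vector $\varphi_rv$. Therefore
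$$h_l(y)=h_l(v_+)+O(\Lambda e^{-cs_0}),\qquad g(y,\xi)=g(\varphi_rv)+O(e^{-\theta s_0}).\tag{25}$$

By (7), the logarithmic differential of $W$ in $y$ is
$$d_y\log J+a_x^-+a_\xi.\tag{26}$$
Define
$$F(y,\zeta)=\sum_{j=1}^N\lambda^{-j}(\alpha_{\zeta,j}+\alpha^-_{\zeta,j})(\nu_\zeta(y)).$$
By Lemma 2 and (H), $F$ satisfies the hypothesis of Lemma 5. Evaluate (26) on $\varphi_rv$, and use Lemma 2 to replace both sources $x,\xi$ by $v_-$. The terms of order $\lambda^0$ cancel by (5). Thus
$$\partial_r\log W=2i\lambda+F(\varphi_rv)+O(\Lambda e^{-ct}).$$
By (24), it follows that
$$W(v,r)=W(v,r_0)\exp\Big(2i\lambda(r-r_0)+\int_{r_0}^rF(\varphi_\tau v)\,d\tau\Big)\big(1+O(\Lambda e^{-cs_0})\big).\tag{27}$$

Make the substitutions (24), (25) and (27) in the integral. The integrand changes by at most $C\Lambda^2e^{-\theta s_0}|W|$, and only where $s\le s_0+2$ and $|t-T|\le2$. By (17), the total error is $O(\Lambda^{-n-2})$. What remains is the integral of Lemma 5, with
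$$\Psi(v,r)=\chi(\sigma(v)-s_0)\,\chi^{(l)}(r-\sigma(v)-T)\,h_l(v_+)\,W(v,r_0)\,e^{-2i\lambda r_0-\int_0^{r_0}F(\varphi_\tau v)d\tau}.$$

We check the hypotheses on $\Psi$. It is supported in $T\le r\le2T$. For $\tau\le r_0$ the maps $v\mapsto\varphi_\tau v$ have Lipschitz constant at most $Ce^{Cr_0}$, and hence so does $\sigma$. We have $|W(v,r_0)|\le\Lambda^ne^{Cr_0}$, and (26) is $O(\Lambda)$. Finally, $h_l(v_+)$ has $C^\vartheta$ norm $O(\Lambda)$, by (2) and (23). So the hypotheses hold with an exponent $k_1$ that is **independent of $C_T$**. We may therefore choose $C_T$ as in Lemma 5, with $k_2=n+2$. This proves (21).

**Step 4: conclusion.** Take $C_T$ also so large that $e^{-\theta T}\le\Lambda^{-n-1}$. For $R_2$ we have $b\Lambda^{n/2}\le C\Lambda^n$. Combine (19) and (20) with (21), using $\min(u,w)\le\sqrt{uw}$. The increments of $R_2g$ in $x$ are at most $C\Lambda^{-1}d(x,x')^{1/2}\|g\|$. Its increments in $\xi$ are at most $C\Lambda^{-1}e^{-\theta m}\|g\|$. Hence $\|R_2\|\le C/\Lambda$. By (16), we may take $\mathcal S=S(1+R_1+R_2)^{-1}$. ∎

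**Proposition 7.** *For large $\Lambda$ there is $\beta\in\mathcal B^1$, pointwise holomorphic in $\lambda\in\mathbb D$, such that*
$$q(a_\xi+\beta_\xi)=0\quad\text{for all }\xi\in\partial X,\qquad\|\beta\|\le C\Lambda^{n+2-N}.$$

*Proof.* By (10), the family $q=(q_\xi)$ has norm at most $C_1\Lambda^{-N}$ in $\mathcal B$. The map $g\mapsto-q+\mathcal Sg\cdot\mathcal Sg$ preserves the ball of radius $2C_1\Lambda^{-N}$, and has Lipschitz constant $O(\Lambda^{2n+4-N})$ there. Let $g$ be its fixed point and put $\beta=\mathcal Sg$. The equation follows from (14).

The cutoff $T$ depends only on $\Lambda$, so all the kernels are holomorphic in $\lambda$. The integrals, the Neumann series and the fixed point iteration converge uniformly on $\mathbb D$. This gives holomorphy. ∎

## 5. The resolvent

Put $\varepsilon=\Lambda^{n+2-N}$. We first transfer the correction from plane waves to spherical waves.

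**Lemma 8.** *There are functions $f_y\in C^1(X)$, continuous in $y$ and holomorphic in $\lambda$, that vanish on $B(y,2)$ and satisfy*
$$|df_y|\le C\varepsilon,\qquad|q(a_y+df_y)|\le C\Lambda\varepsilon\,e^{-\theta r_y}\quad\text{where }r_y\ge2.$$

*Proof.* Choose a continuous unit vector field on $X$. Let $\xi_\pm$ be the endpoints of the geodesic that it determines at $y$. Write $r=r_y$, $\beta_\pm=\beta_{\xi_\pm}$, and $f_\pm(x)=\int_y^x\beta_\pm$. Then $df_\pm=\beta_\pm$.

Choose a partition of unity $\psi_++\psi_-=1$ on $X\setminus\{y\}$ by fixed smooth functions of the angle at $y$, with $\psi_\pm=0$ within angle $\pi/3$ of $\xi_\pm$. Since $\nu_y\psi_\pm=0$, (9) gives $|d\psi_\pm|\le Ce^{-r}$ for $r\ge1$. Hence $\mathcal L_{\nu_y}\nabla d\psi_\pm=O(e^{-r})$. Applying (9) from radius $1$, and then from radius $r/2$, gives $|\nabla d\psi_\pm|\le Ce^{-r/2}$.

For $x\in\operatorname{supp}\psi_\pm$, (2) and (3) give $(y|\xi_\pm)_x\ge r-C$. So on the intersection of the supports, (1) gives $(\xi_+|\xi_-)_x\ge r-C$, and hence $|\beta_+-\beta_-|\le C\varepsilon e^{-\theta r}$. This intersection is a union of rays from $y$. Integrating along them gives $|f_+-f_-|\le C\varepsilon$ there.

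Define
$$f_y=(1-\chi(r-2))(\psi_+f_++\psi_-f_-).$$
For $r\ge3$ the preceding estimates give
$$df_y=\beta_\pm+O(\varepsilon e^{-\theta r})\ \text{ on }\operatorname{supp}\psi_\pm,\qquad\Delta f_y=\sum_\pm\psi_\pm\operatorname{div}\beta_\pm+O(\varepsilon e^{-\theta r}).$$
Now $q(a_y+df_y)=q_y-\Delta f_y-2a_y\cdot df_y-df_y\cdot df_y$. Using (10) to replace $y$ by $\xi_\pm$ on $\operatorname{supp}\psi_\pm$, we obtain
$$q(a_y+df_y)=\sum_\pm\psi_\pm\,q(a_{\xi_\pm}+\beta_\pm)+O(\Lambda\varepsilon e^{-\theta r}).$$
The sum vanishes by Proposition 7. For $2\le r\le3$ the bounds follow from $\operatorname{div}\beta_\pm=O(\Lambda\varepsilon)$, which is a consequence of (14). ∎

Put $\tilde E(x,y)=E(x,y)e^{f_y(x)}$, and write $(H_x-\lambda^2)\tilde E=\delta_y+Q$. By (8), (11) and Lemma 8,
$$|Q(x,y)|\le C\Lambda^{2n+3-N}\hat J(x,y)^{-1/2}e^{-\theta d(x,y)/2}.\tag{28}$$
We use the same letters for kernels and their integral operators.

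For $o\in X$, let $\mathcal Y_o$ be the weighted $L^\infty$ space of functions bounded by a multiple of
$$\varpi_o=\hat J(o,\cdot)^{-1/2}e^{-\theta r_o/4}.$$
This weight is in $L^2(X)$, and changing $o$ gives an equivalent norm. By (28) and Lemma 3,
$$\int|Q(x,y)|\frac{\varpi_o(y)}{\varpi_o(x)}\,dy\le C\Lambda^{2n+3-N}\int m_o(x,y)e^{-\theta d(x,y)/4}dy\le C\Lambda^{2n+3-N}.$$
So $1+Q$ is invertible on $\mathcal Y_o$ by a Neumann series. By (8), (11) and polar integration, $\tilde E$ maps $\mathcal Y_o$ to $L^\infty(B(o,1))$ with norm $O(\Lambda^n)$. In particular, it maps $\mathcal Y_o$ into $L^\infty_{\rm loc}$.

**Proposition 9.** *If $\lambda\in\mathbb D$ and $\operatorname{Im}\lambda>0$, then*
$$(H-\lambda^2)^{-1}=\tilde E(1+Q)^{-1}\quad\text{on }\mathcal Y_o.\tag{29}$$

*Proof.* We first show that $u=\tilde E(\cdot,y)$ is square integrable away from $y$. The pointwise bound (11) does not give this, so we use conservation of current.

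For $r_y>2$ we have $(d+iA)u=\tilde au$, where $\tilde a=a_y+df_y$. Hence
$$\operatorname{div}(|u|^2\operatorname{Im}\tilde a)=-|u|^2\operatorname{Im}\big(\lambda^2+q(\tilde a)\big).$$
Since $\operatorname{Im}\tilde a(\nu_y)=\Lambda+O(1)$, the flux
$$\mathcal F(r)=\int_{r_y=r}|u|^2\operatorname{Im}\tilde a(\nu_y)$$
is comparable to $\Lambda\int_{r_y=r}|u|^2$. We have $\operatorname{Im}\lambda^2>0$, so the divergence theorem and Lemma 8 give
$$\mathcal F'\le(-c_\lambda+Ce^{-\theta r})\mathcal F$$
for some $c_\lambda>0$. Thus $\mathcal F$ decays exponentially, and $u\in L^2(\{r_y\ge3\})$ uniformly in $y$.

Let $g$ be bounded with compact support. Then $\tilde Eg\in L^2$, and $(H-\lambda^2)\tilde Eg=(1+Q)g\in L^2$ as distributions. Essential self-adjointness gives
$$\tilde Eg=(H-\lambda^2)^{-1}(1+Q)g.$$
Truncation and dominated convergence extend this identity to all $g\in\mathcal Y_o$. This proves (29). ∎

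### Proof of Theorem A

The right side of (29), applied to a bounded compactly supported $f$, is holomorphic on all of $\mathbb D$ with values in $L^2_{\rm loc}$. As $\Lambda$ varies, these discs cover a real half-line. The continuations agree on overlaps, because they agree in the upper half-plane. By Stone's formula, the spectral measure of $f$ is absolutely continuous on a half-line $(z_0,\infty)$ that does not depend on $f$. Such $f$ are dense in $L^2(X)$. This proves part 2.

For $d(x,y)\le1$, the kernel of (29) is $E^0+\mathcal R$, where
$$\mathcal R(\cdot,y)=-\tilde E(1+Q)^{-1}[Q(\cdot,y)].$$
It is holomorphic in $\lambda\in\mathbb D$. Taking $o=y$ and using (28), we get $|\mathcal R(x,y)|\le C\Lambda^{3n+3-N}$.

Let $g_\delta$ be the indicator function of $B(x,\delta)$ divided by its volume, with $\delta<\frac12$. At real $z=\lambda^2$, the spectral measure of $g_\delta$ has density
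$$\pi^{-1}\operatorname{Im}\big((E^0+\mathcal R)g_\delta,g_\delta\big)_{L^2}.$$
By Lemma 1 the kernels $u_j$ are Hermitian. So the imaginary part of $E^0$, as a quadratic form, has kernel $\sum_{j\le N}u_j\operatorname{Im}\Phi_j$. Now $\Phi_j=\partial_z^j\Phi_0$, and $\Phi_0$ is the Euclidean outgoing Green function, for which
$$\pi^{-1}\operatorname{Im}\Phi_0=\frac{\lambda^{n-2}}{2(2\pi)^n}\int_{S^{n-1}}e^{i\lambda r\omega_1}d\omega.$$
This expression is smooth down to $r=0$.

Let $\delta\to0$. For bounded intervals $I$ the kernel of $\mathbf 1_I(H)$ is smooth, so $(\mathbf 1_I(H)g_\delta,g_\delta)\to\mathbf 1_I(H)(x,x)$. By Montel's theorem, along a subsequence $(\mathcal Rg_\delta,g_\delta)$ converges locally uniformly on $\mathbb D$ to a holomorphic function of size $O(\Lambda^{3n+3-N})$. Hence $\varrho_x$ exists, is real analytic, and satisfies
$$\varrho_x(z)=\frac{|S^{n-1}|}{2(2\pi)^n}\sum_{j=0}^Nu_j(x,x)\frac{d^j}{dz^j}z^{n/2-1}+O(z^{(3n+3-N)/2}).$$
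Since $N$ is arbitrary, this is the asserted expansion. After increasing $z_0$, the leading term makes $\varrho_x$ positive on $(z_0,\infty)$. This proves part 3. Every open subinterval of $(z_0,\infty)$ therefore has a nonzero spectral projection, which proves part 1. ∎

### Proof of Theorem B

The group $\Gamma$ is torsion-free and word hyperbolic, and $M$ is a classifying space for it. The operator $H$ commutes with the magnetic translations. Up to sign, the class of their multiplier $\sigma$ is the image of $[B]/2\pi$ in $H^2(\Gamma,\mathbb R/\mathbb Z)$. So $\sigma$ is rational and has trivial Dixmier–Douady invariant.

Hyperbolic groups satisfy the Baum–Connes conjecture with coefficients [La], and this contains the twisted conjecture [Ma, §2.1]. Theorem B of [Ma] applies to a torsion-free group of finite rational cohomological dimension that satisfies the twisted conjecture, and to a rational multiplier with trivial Dixmier–Douady invariant. It states that the traces of nonzero projections over $C_r^*(\Gamma,\sigma)$ have a positive lower bound.

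By [BS], such a lower bound implies that $H$ has only finitely many gaps in $(-\infty,z_0]$. By Theorem A there are none above $z_0$. ∎
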